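\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage{hyperref}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Hy{{\mathbf H}}
\def\bn{{\mathbf n}}
\def\bm{{\mathbf m}}
\def\F{{\mathcal F}}
\def\M{{\mathcal M}}
\def\K{{\mathcal K}}
\def\Sp{{\mathrm{Sp}}}
\def\GL{{\mathrm{GL}}}
\def\Sym{{\mathrm{Sym}}}
\def\st{{\mathrm{st}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rank}{rank}
\def\smat#1#2#3#4{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\title[Maass spaces for the Miyawaki lifts]{Maass spaces for the Miyawaki lifts and a construction of the lift of type II}
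\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For $0\le r<n/2$ we introduce linear relations among the Fourier coefficients of Siegel modular forms of degree $n$, the Maass relations of depth $r$. In even weight $k>n+1$ we show that their cuspidal solutions are spanned by the eigenforms whose Arthur parameter contains a block of length at least $n-r$ attached to an elliptic modular form. We also construct Miyawaki's lift of type II by an explicit Fourier series, from any degree $r$ to any larger degree of the same parity. In every odd degree $n\ge5$ we prove that the lifts of type I and type II of two elliptic modular forms do not vanish and form a basis of the Maass space of depth one.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
The Saito-Kurokawa lifts have two descriptions: they are given by an explicit Fourier series, and they span the space of cuspidal solutions of the Maass relation (cf.~\cite{EZ}). Both descriptions extend to the Duke-Imamoglu-Ibukiyama-Ikeda lifts. The Fourier series is due to Ikeda~\cite{Ik}, and the characterization by linear relations is due to Kohnen~\cite{Ko}, Kohnen-Kojima~\cite{KK} and Yamana~\cite{Ya}.

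Miyawaki~\cite{Mi} predicted two further lifts, from pairs $(f,g)$ of elliptic modular forms to Siegel cusp forms of degree three and weight $k$ (see also Heim~\cite{He}). The weights of $(f,g)$ are $(2k-4,k)$ for type~I and $(2k-2,k-2)$ for type~II. Ikeda~\cite{Ik2} constructed the lift of type~I in general degrees by restricting his lift to a block diagonal, on the assumption that the resulting integral is not zero. For work on this assumption see \cite{At2,IKK,KY}. Hayashida~\cite{Ha} recovered the standard $L$-function of this Miyawaki-Ikeda lift, in the case of two elliptic modular forms, from generalized Maass relations. His relations hold among the Fourier-Jacobi coefficients of the kernel function, and they do not describe the image of the lift.

Eigenforms with the predicted standard $L$-functions exist for both types by Arthur's multiplicity formula (Chenevier-Lannes~\cite{CL}, Atobe~\cite{At}). That argument gives no information on Fourier coefficients. To our knowledge the lift of type~II has not been constructed (cf.~\cite[Remark~1.2]{At}), and neither lift has been characterized by relations of Maass type.

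This article has three results.
\begin{enumerate}
\item We characterize the lifts of Miyawaki type from degree $r$ to degree $n>2r$ by linear relations among Fourier coefficients which do not depend on the weight (Theorem~\ref{thm:maass}).
\item We construct the lift of type~II in general degrees (Theorem~\ref{thm:II}).
\item In odd degree $n\ge5$ we show that both lifts of two elliptic modular forms are non-zero and that together they give a basis of the space of solutions (Theorem~\ref{thm:nonzero} and Corollary~\ref{cor:basis}).
\end{enumerate}

\subsection{}\label{ss:results}
Let $S_k(\Gamma_n)$ be the space of cusp forms of weight $k$ for $\Gamma_n=\Sp_n(\Z)$. The weight $k$ is always even. Let $L$ be a lattice in a positive definite quadratic space $(V,Q)$ of dimension $n$ over $\Q$. For $F\in S_k(\Gamma_n)$ we write $a_F(L)$ for the Fourier coefficient of $F$ at a Gram matrix of $L$. It is zero unless $Q(L)\subset\Z$.

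Let $p$ be a prime, and let $\Lambda$ be a $\Z_p$-lattice in a non-degenerate subspace of $V_p=V\otimes\Q_p$. We call $\Lambda$ \textit{$r$-admissible} if $Q(\Lambda)\subset\Z_p$ and if $Q \bmod p$ does not vanish identically on any subspace of $\Lambda/p\Lambda$ of codimension at most $r$. The compact group $O(\Lambda)$ acts on $V_p$, trivially on $\Lambda^\perp$. It acts on the lattices in $V$ by moving their completions at $p$. The \textit{Maass relations of depth $r$} are
\begin{equation}\label{eq:maass}
\int_{O(\Lambda)}\det(u)\,a_F(uL)\,du=0
\end{equation}
for all $V$, $L$, $p$ and all $r$-admissible $\Lambda$. Each of them is a finite sum with signs. We denote by $\M_k^{n,r}\subset S_k(\Gamma_n)$ the space of their solutions.

Here is an example. Let $p$ be odd and let $\Lambda$ be an orthogonal summand of $L_p$ which is a sum of $r+1$ hyperbolic planes. The maximal totally singular subspaces $X$ of $\Lambda/p\Lambda$ form two families $\mathcal X^+$ and $\mathcal X^-$. Let $L_X\subset L$ consist of the vectors whose $\Lambda$-component reduces into $X$. Then (\ref{eq:maass}) for $L_X$ reads
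\[
\sum_{X\in\mathcal X^+}a_F(L_X)=\sum_{X\in\mathcal X^-}a_F(L_X).
\]

We write $\pi_f$ for the automorphic representation of an elliptic eigenform $f$. Arthur parameters are recalled in Section~\ref{ss:arthur}. A summand $\pi_f[d]$ with $f\in S_{2\kappa}(\Gamma_1)$ contributes the factor $\prod_{i=1}^dL(s+\kappa+\frac d2-i,f)$ to the standard $L$-function.

\begin{theorem}\label{thm:maass}
Let $n\ge2$, $0\le r<n/2$ and $k>n+1$. Then $\M_k^{n,r}$ is spanned by Hecke eigenforms. An eigenform belongs to $\M_k^{n,r}$ if and only if its Arthur parameter has a summand $\pi_f[d]$, where $f$ is an elliptic cusp form of level one and $d\ge n-r$.
\end{theorem}

We turn to the construction. Let $f\in S_{2\kappa}(\Gamma_1)$ be a normalized eigenform with $p$-th coefficient $p^{\kappa-1/2}(\alpha_p+\alpha_p^{-1})$. Let $\sum c(m)q^m$ be a corresponding eigenform in the Kohnen plus space of weight $\kappa+\frac12$. Let $M$ be a non-degenerate half-integral matrix of even size $N$ and signature $(s_+,s_-)$, and assume that $\sgn M:=s_+-s_-\equiv2\kappa \bmod 4$. Write $(-1)^{N/2}\det 2M=D_Mf_M^2$ with a fundamental discriminant $D_M$ and an integer $f_M>0$. We put
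\begin{equation}\label{eq:A}
A(M):=c(|D_M|)\,f_M^{\kappa-\frac12}\prod_p\widetilde F_p(M,\alpha_p),
\end{equation}
where $\widetilde F_p$ is the normalized Siegel series (Section~\ref{ss:siegel}). Ikeda's theorem~\cite{Ik} says that, for $N\equiv2\kappa\bmod4$, the numbers $A(M)$ with $M>0$ are the Fourier coefficients of a form in $S_{\kappa+N/2}(\Gamma_N)$. We use the same formula for \textit{indefinite} $M$.

Suppose that $(u_R)$, indexed by a lattice, is the family of Fourier coefficients of a continuous periodic function. We then write $\sum^*_Ru_R$ for the value of this function at $0$. This is the Fej\'er sum of the series, and it is the usual sum if the series converges absolutely.

\begin{theorem}\label{thm:II}
Let $n>r\ge1$, $n\equiv r\bmod2$ and $k>n+r$. Put $l=k-n+r$ and $2\kappa=k+l$, and let $f\in S_{2\kappa}(\Gamma_1)$ be a normalized eigenform. For positive definite half-integral matrices $T$ and $S$ of sizes $n$ and $r$, the number
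\[
C(T,S):=(\det T)^{k-\frac{n+1}2}(\det S)^{l-\frac{r+1}2}
\sideset{}{^*}\sum_{R\in M_{n,r}(\Z)}\frac{A(M)}{|\det M|^{\kappa-\frac12}},
\quad M=\begin{pmatrix}T&\frac12R\\ \frac12{}^tR&-S\end{pmatrix},
\]
is defined, and
\[
\K(Z,W):=\sum_{T,S}C(T,S)\,e^{2\pi i\tr(TZ)}e^{2\pi i\tr(SW)}\ \in\ S_k(\Gamma_n)\otimes S_l(\Gamma_r).
\]
For an eigenform $g\in S_l(\Gamma_r)$ put $\F^{\mathrm{II}}_{f,g}(Z):=\langle\K(Z,\cdot),g\rangle$. If this form is not zero, it is an eigenform and
\begin{equation}\label{eq:LII}
L(s,\F^{\mathrm{II}}_{f,g},\st)=L(s,g,\st)\prod_{i=1}^{n-r}L(s+k-i,f).
\end{equation}
\end{theorem}

For $(n,r)=(3,1)$ this is the $L$-function of Miyawaki's second conjecture.

Now let $r=1$ and let $n$ be odd. For normalized eigenforms $f\in S_{2k-n-1}(\Gamma_1)$ and $g\in S_k(\Gamma_1)$, the Miyawaki-Ikeda lift is $\F^{\mathrm I}_{f,g}(Z)=\langle I_f(\mathrm{diag}(Z,\cdot)),g\rangle$, where $I_f$ is Ikeda's lift of $f$ to degree $n+1$. By \cite{Ik2} (see also \cite{Ha}), if it is not zero, it is an eigenform with
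\begin{equation}\label{eq:LI}
L(s,\F^{\mathrm I}_{f,g},\st)=L(s,g,\st)\prod_{i=2}^{n}L(s+k-i,f).
\end{equation}

\begin{theorem}\label{thm:nonzero}
If $r=1$ and $n\ge5$ is odd, then none of the forms $\F^{\mathrm I}_{f,g}$ and $\F^{\mathrm{II}}_{f,g}$ is zero.
\end{theorem}

\begin{cor}\label{cor:basis}
Let $n\ge3$ be odd and let $k>n+1$. An eigenform in $S_k(\Gamma_n)$ satisfies the Maass relations of depth one if and only if its standard $L$-function is the right hand side of (\ref{eq:LI}), or of (\ref{eq:LII}) with $r=1$, for some $f$ and $g$. If $n\ge5$, the forms $\F^{\mathrm I}_{f,g}$ and $\F^{\mathrm{II}}_{f,g}$, with $f$ and $g$ normalized, are a basis of $\M_k^{n,1}$. Thus
\[
\M_k^{n,1}\cong\bigl(S_{2k-n-1}(\Gamma_1)\otimes S_k(\Gamma_1)\bigr)\oplus\bigl(S_{2k-n+1}(\Gamma_1)\otimes S_{k-n+1}(\Gamma_1)\bigr).
\]
\end{cor}

Theorem~\ref{thm:maass} and Corollary~\ref{cor:basis} use Arthur's classification. Theorems~\ref{thm:II} and~\ref{thm:nonzero} do not. We do not prove the non-vanishing of the explicit lifts for $n=3$ or for $r\ge2$. For $r\ge2$, Theorem~\ref{thm:maass} also covers eigenforms which are of neither type~I nor type~II, and we do not construct these.

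Section~\ref{sec:notation} fixes notation and quotes the facts on eigenforms that we need. Theorem~\ref{thm:maass} is proved in Section~\ref{sec:maass}. Section~\ref{sec:indef} studies the numbers $A(M)$ for indefinite $M$. Theorem~\ref{thm:II} is proved in Section~\ref{sec:II}, and the last two results in Section~\ref{sec:two}.

\section{Siegel eigenforms and their parameters}\label{sec:notation}

\subsection{Symbols}
We put $T[a]={}^taTa$ and $e(x)=e^{2\pi i\tr x}$. Let $e_p$ be the character of $\Q_p$ which equals $e(-x)$ on $\Z[1/p]$. We extend it to matrices by the trace. The set of half-integral symmetric matrices of size $m$ is $\Sym_m^*$.

For a quadratic form $Q$ we put $(v,w)=Q(v+w)-Q(v)-Q(w)$. The Gram matrix $Q(x)$ of $x\in V^m$ is defined by $Q(x)[w]=Q(xw)$. A lattice $L$ is integral if $Q$ takes integral values on it. Its dual is $L^*$, and $L(c)$ is $L$ with the form $cQ$. We write $L_T$ for $\Z^n$ with the form $T[v]$, and $\Hy$ for the hyperbolic plane with the form $xy$. A function of Gram matrices which is invariant under change of basis is also regarded as a function of lattices.

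\subsection{Representations generated by cusp forms}\label{ss:rep}
Fix a prime $p$. Put $G_n=\Sp_n(\Q_p)$, $K_n=\Sp_n(\Z_p)$,
\[
\bn(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix},\qquad \bm(a)=\begin{pmatrix}a&0\\0&{}^ta^{-1}\end{pmatrix},\qquad U=\{\bn(b)\}.
\]
We use the usual symbols $\times$ and $\rtimes$ for normalized parabolic induction. Let $\mathcal H_n$ be the Hecke algebra of $(G_n,K_n)$. An eigenform means an eigenform of these algebras for all $p$.

The group $\Sp_n(\Z[1/p])$ acts by $\gamma F=F|_k\gamma^{-1}$ on the cusp forms of weight $k$ and $p$-power level. This extends to a smooth unitary representation of $G_n$. For $F\in S_k(\Gamma_n)$ let $\pi_{F,p}$ be the subrepresentation generated by $F$. If $F$ is an eigenform, then $\pi_{F,p}$ is the irreducible unramified representation with the Satake parameter of $F$. If $T>0$ is rational and half-integral away from $p$, the $T$-th Fourier coefficient of $\bn(b)\bm(a)F$ is
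\begin{equation}\label{eq:translate}
e_p(Tb)\,|\det a|_p^k\,a_F(aL_T).
\end{equation}

\subsection{Arthur parameters}\label{ss:arthur}
Let $F\in S_k(\Gamma_n)$ be an eigenform with $k>n+1$. By \cite{Ar} and \cite[Chapter~8]{CL} there is a unique formal sum $\boxplus_i\,\pi_i[d_i]$, the Arthur parameter of $F$, such that
\[
L(s,F,\st)=\prod_i\prod_{j=1}^{d_i}L\bigl(s+\tfrac{d_i+1}2-j,\pi_i\bigr).
\]
Here $\pi_i$ is a self-dual cuspidal representation of $\mathrm{PGL}_{m_i}$ over $\Q$ which is unramified at all primes, and $\sum m_id_i=2n+1$. We use the following facts.
\begin{enumerate}
\item[(A1)] The representation $\pi_i$ is symplectic if $d_i$ is even, and orthogonal otherwise.
\item[(A2)] The numbers $w+\frac{d_i+1}2-j$, where $w$ runs over the infinitesimal character of $\pi_i$ and $1\le j\le d_i$, are together $0,\pm(k-1),\dots,\pm(k-n)$.
\item[(A3)] The parameter determines $F\in S_k(\Gamma_n)$ up to a scalar (\cite{AMR,CL}; see also \cite[Theorem~1.3]{At}).
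\item[(A4)] The Satake parameters of each $\pi_i$ have absolute value one. For a prime $\ell$ there is an $\ell$-adic Galois representation of dimension $2n+1$, unramified outside $\ell$, whose Frobenius elements give the Euler factors of $L(s,F,\st)$. It is Hodge-Tate with the weights in (A2) (\cite{CH,Cl}; see \cite[\S8.2]{CL}).
\end{enumerate}
If $m_i$ is odd, the infinitesimal character of $\pi_i$ contains $0$. Since $k-n\ge2$, (A2) then forces $d_i=1$. If $m_i=2$, then $\pi_i$ is symplectic and $d_i$ is even. In that case (A2) shows that $\pi_i$ is a discrete series at infinity, so $\pi_i=\pi_f$ for a cusp form $f$ of level one.

\section{Maass relations of depth $r$}\label{sec:maass}

\subsection{The local form of the relations}
Let $G_n$ act on column vectors $Y\oplus Y'$, where $Y=\Q_p^n$ is given by the first $n$ coordinates. A non-degenerate symmetric matrix $T$ over $\Q_p$ defines a quadratic form on $Y$ and a character $\psi_T(\bn(b))=e_p(Tb)$ of $U$. For a smooth representation $\pi$ of $G_n$, let $J_T(\pi)$ be the largest quotient on which $U$ acts by $\psi_T$. The group $O(T)$ acts on it through $\bm$.

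We say that $\pi$ has \textit{property $(M_r)$} if, for all $T$ and all $r$-admissible $\Lambda\subset(Y,T)$, the character $\det$ of $O(\Lambda)$ does not occur in $J_T(\pi)$. Since $J_T$ is exact and $O(\Lambda)$ is compact, this property passes to subquotients.

\begin{lemma}\label{lem:local}
A form $F\in S_k(\Gamma_n)$ satisfies the relations (\ref{eq:maass}) at $p$ if and only if $\pi_{F,p}$ has property $(M_r)$.
\end{lemma}
\begin{proof}
The $T$-th Fourier coefficient is a functional on $J_T(\pi_{F,p})$. Hence (\ref{eq:translate}) shows that $(M_r)$ implies (\ref{eq:maass}) for $L=L_T$.

Conversely, assume (\ref{eq:maass}), and fix $T$ over $\Q_p$ and $\Lambda$. By the Iwasawa decomposition, $J_T(\pi_{F,p})$ is spanned by the images of the forms $\bm(a)F$. So we must show that
\[
F'=\int_{O(\Lambda)}\det(u)\,\bm(ua)F\,du
\]
maps to zero in it. Choose a compact open subgroup $K'\subset\GL_n(\Q_p)$ which fixes each of the finitely many lattices $ua\Z_p^n$. The set $\Omega=\{T[\gamma]:\gamma\in K'\}$ is a neighborhood of $T$. If $T'=T[\gamma]\in\Omega$, then $\gamma^{-1}\Lambda$ is $r$-admissible in $(Y,T')$, its orthogonal group is $\gamma^{-1}O(\Lambda)\gamma$, and $\gamma^{-1}u\gamma\, a\Z_p^n=ua\Z_p^n$. By (\ref{eq:translate}) and (\ref{eq:maass}), all Fourier coefficients of $F'$ with index in $\Omega$ therefore vanish. For a large compact open subgroup $U_0\subset U$, averaging over $U_0$ against $\psi_T^{-1}$ retains only coefficients with index in $\Omega$. This average kills $F'$, as required.
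\end{proof}

\subsection{Representations which satisfy the relations}
The next proposition is an integral variant of Rallis' observation~\cite{Ra} that the determinant of $O(V)$ is not a quotient of the Schwartz space of $V^r$ for $r<\dim V$.

\begin{prop}\label{prop:yes}
Let $\chi$ be an unramified character of $\Q_p^\times$ and let $\sigma$ be a smooth representation of $G_r$. Then $\pi=\chi({\det}_{n-r})\rtimes\sigma$ has property $(M_r)$.
\end{prop}
\begin{proof}
Fix $T$ and $\Lambda$. We first note that every subspace $Z\subset Y$ of dimension $r$ is fixed pointwise by a reflection in $O(\Lambda)$. Indeed, the vectors of $\Lambda$ orthogonal to $Z$ form a primitive sublattice of corank at most $r$. It contains a vector $v$ with $Q(v)\in\Z_p^\times$, and we take the reflection $x\mapsto x-(x,v)Q(v)^{-1}v$.

The space of $\pi$ consists of the sections of an equivariant sheaf on the variety of isotropic subspaces $X\subset Y\oplus Y'$ of dimension $n-r$. In the rest of this proof $\perp$ refers to the symplectic form. An element which stabilizes $X$, has unit determinant on $X$ and is trivial on $X^\perp/X$ acts trivially on the fiber at $X$.

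Suppose that $X\cap Y$ contains a vector $y_0\ne0$. For $y\in Y$ put $b=y_0{}^ty+y\,{}^ty_0$. Then $\bn(b)$ is unipotent and changes the vectors of $X^\perp$ by multiples of $y_0$, so it acts trivially on the fiber at $X$. But $\psi_T(\bn(b))=e_p(2\,{}^ty_0Ty)\ne1$ for some $y$. Thus no $U$-orbit in the closed set $\{X\cap Y\ne0\}$ carries a non-zero $\psi_T$-equivariant distribution. By \cite[\S6]{BZ} the same holds for the closed set itself. Hence $J_T(\pi)$ is spanned by the sections $\xi$ with compact support in the open set $\{X\cap Y=0\}$.

Let $\mathcal G$ be the Grassmannian of the subspaces $X\subset Y'$. The action map from $U\times\mathcal G$ to this open set is a surjective submersion. So the support of $\xi$ lies in $U_0\mathcal G$ for a compact open subgroup $U_0\subset U$, which we may take to be normalized by $\bm(O(\Lambda))$. Let $\xi'$ be the projection of $\xi$ to the $\psi_T\otimes\det$-eigenspace of $U_0\rtimes\bm(O(\Lambda))$. It is again supported in $U_0\mathcal G$.

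For $X\in\mathcal G$ put $Z=Y\cap X^\perp$, and take a reflection $u\in O(\Lambda)$ fixing $Z$ pointwise. Then $\bm(u)$ stabilizes $X$ with determinant $-1$ and is trivial on $X^\perp/X=Z\oplus Z^*$. Hence $\xi'(X)=-\xi'(X)$. It follows that $\xi'=0$, which proves the proposition.
\end{proof}

\subsection{Representations which violate the relations}

\begin{lemma}\label{lem:split}
Let $p$ be odd. Let $V'=W_1'\perp\dots\perp W_t'$ be a split quadratic space over $\Q_p$ of dimension $2m$, with $\dim W_i'\le m$ for all $i$. Then $V'$ contains a lattice $\Lambda\cong\Hy^m$ such that every $u\in O(\Lambda)$ which stabilizes all $W_i'$ has determinant one.
\end{lemma}
\begin{proof}
There is a maximal totally singular subspace $X'$ which meets every $W_i'$ trivially. To see this, fix one of the two families of such subspaces. It is a rational variety, and each $W_i'$ imposes a Zariski open condition, so it suffices to satisfy each condition over $\overline\Q_p$. Take an orthonormal basis $v_1,\dots,v_{2m}$ whose first $m$ vectors span a space containing $W_i'$. The vectors $v_j\pm\sqrt{-1}\,v_{m+j}$, with suitable signs, span a subspace of the required kind in either family.

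Let $X$ be a totally singular complement of $X'$. The projection $\mathrm{pr}:V'\to X$ is injective on each $W_i'$. Choose a lattice in each $W_i'$, and let $X_0\subset X$ be the sum of their projections. Let $X_0'\subset X'$ be the dual lattice and put $\Lambda=p^jX_0\oplus p^{-j}X_0'$. Each $N_i=W_i'\cap\mathrm{pr}^{-1}(X_0)$ is a lattice. For large $j$ we have $W_i'\cap\Lambda=p^jN_i$, and $w\equiv\mathrm{pr}(w)\bmod p\Lambda$ for $w\in p^jN_i$. So the reductions of the lattices $W_i'\cap\Lambda$ span exactly the reduction of $p^jX_0$. Thus $u\bmod p$ stabilizes a maximal totally singular subspace, and $\det u\equiv1\bmod p$.
\end{proof}

\begin{prop}\label{prop:no}
Let $p$ be odd and $2r<n$. Let $n=n_1+\dots+n_t$ with $1\le n_i<n-r$, and let $\chi_i$ be unramified characters. Then $\pi=\chi_1({\det}_{n_1})\times\dots\times\chi_t({\det}_{n_t})\rtimes1$ does not have property $(M_r)$.
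\end{prop}
\begin{proof}
Write $\pi=\rho\rtimes1$, where $\rho$ is a representation of $\GL_n(\Q_p)$. The sections supported on the big cell contribute to $J_T(\pi)$ the subrepresentation $u\mapsto\rho({}^tu^{-1})$ of $O(T)$. This is the space of sections of a line bundle on the variety of flags of type $(n_t,\dots,n_1)$ in $Y$. Compact subgroups of the stabilizer of a flag act trivially on its fiber. By restriction to an $O(\Lambda)$-orbit, which is closed, we see that $\det$ occurs as soon as it is trivial on the stabilizer of one flag in $O(\Lambda)$.

It is therefore enough to find a quadratic space $W_1\perp\dots\perp W_t$ with $\dim W_i=n_i$, and an $r$-admissible $\Lambda$ in it, such that every $u\in O(\Lambda)$ stabilizing all $W_i$ has determinant one.

Assume first that $n\ge2r+2$. Then $\sum_i\min(n_i,r+1)\ge2r+2$. This is clear unless exactly one $n_i$ exceeds $r+1$, and in that case it follows from $n-n_i\ge r+1$. So we can choose a split space $V'=\perp_iW_i'$ of dimension $2r+2$ with $\dim W_i'\le\min(n_i,r+1)$. Enlarge each $W_i'$ to a space $W_i$ of dimension $n_i$ by adding an orthogonal summand. The lattice of Lemma~\ref{lem:split} has the required properties.

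Now let $n=2r+1$. Then $n_i\le r$, so $t\ge3$. If $t\ge4$, the two smallest $n_i$ have sum at most $r$. Merging them only enlarges the stabilizer, so we may assume that $t=3$. Take a split space $V'=W_1'\perp W_2'\perp W_3'$ with $\dim W_i'=n_i-1$, and a lattice $\Lambda'\cong\Hy^{r-1}$ in it as in Lemma~\ref{lem:split}. Let $E$ be the unimodular anisotropic binary lattice. In a ternary space $\Q_pE\perp\Q_pv$ choose an orthogonal basis $v_1,v_2,v_3$ with $(v,v_i)\ne0$ for all $i$. Put
\[
W_i=W_i'\perp\Q_pv_i,\qquad \Lambda=\Lambda'\perp E.
\]
The space $\Lambda/p\Lambda$ has dimension $2r$ and Witt index $r-1$, so $\Lambda$ is $r$-admissible. An element $u\in O(\Lambda)$ fixes $v$. If it stabilizes all $W_i$, it fixes the three projections of $v$, and hence $v_1,v_2,v_3$. Then $u$ lies in $O(\Lambda')$ and stabilizes all $W_i'$, so $\det u=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:maass}}
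Let $t$ be a Hecke operator at a prime $q$. Then $\pi_{tF,p}$ is a subrepresentation of $\pi_{F,p}$ if $q=p$, and a quotient of it if $q\ne p$. By Lemma~\ref{lem:local}, the space $\M_k^{n,r}$ is stable under all Hecke operators. Hence it is spanned by eigenforms.

Let $F$ be an eigenform. If its parameter contains $\pi_f[d]$ with $d\ge n-r$, then for every $p$ the Satake parameter shows that $\pi_{F,p}$ is a subquotient of a representation as in Proposition~\ref{prop:yes}. Thus $F\in\M_k^{n,r}$.

Suppose that there is no such summand. If $d_i\ge n-r$, then $d_i\ge(n+1)/2>1$. So $m_i$ is even and $m_i\le3$, and $\pi_i=\pi_f$ for some $f$. We conclude that $d_i<n-r$ for all $i$.

The Hodge-Tate weights in (A4) are distinct. By Sen's theorem~\cite{Se}, the Zariski closure of the image of the Galois representation contains the Hodge-Tate cocharacter, after extension of scalars. So the discriminant of the characteristic polynomial is not identically zero on the image. By the Chebotarev density theorem there is an odd prime $p$ at which the $2n+1$ eigenvalues of the standard Satake parameter of $F$ are distinct.

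The Satake parameter of each $\pi_i$ is stable under inversion and has determinant one, and $m_i$ is even when $d_i>1$. Hence these eigenvalues consist of $1$ and of strings
\[
\beta_j^{\pm1}p^{\frac{n_j+1}2-i}\qquad(1\le i\le n_j),
\]
where $|\beta_j|=1$, $n_j<n-r$ and $\sum n_j=n$. We regard $\{1\}$ as a further string. If two members of different strings had ratio $p$, the two strings would have the same center and lengths of the same parity, so they would meet. This is impossible.

Thus the corresponding unramified character of the diagonal torus is regular, and all coroots on which it equals $|\cdot|_p$ belong to the Levi subgroup $\prod\GL_{n_j}$. By Rodier~\cite{Ro}, a regular principal series has length $2^\nu$, where $\nu$ is the number of these coroots. The length is therefore the same for $G_n$ and for the Levi subgroup. It follows that the representation $\chi_1({\det}_{n_1})\times\dots\times\chi_t({\det}_{n_t})\rtimes1$, with $\chi_j(p)=\beta_j$, is irreducible. So it is $\pi_{F,p}$. Proposition~\ref{prop:no} and Lemma~\ref{lem:local} now give $F\notin\M_k^{n,r}$. \qed

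\section{Ikeda's coefficients at indefinite matrices}\label{sec:indef}

\subsection{Siegel series}\label{ss:siegel}
For a non-degenerate symmetric matrix $M$ of size $N$ over $\Q_p$, the Siegel series $b_p(M,X)$ is the polynomial such that, for large integers $s$, the value $b_p(M,p^{-s})$ is the density of representations of $M$ by $\Hy^s$ over $\Z_p$. Densities are taken for the measures which give volume one to the lattices and to the half-integral matrices. The series vanishes unless $M$ is half-integral, and it does not change when $M$ is multiplied by a unit. For half-integral $M$ of even size one has $b_p=\gamma_pF_p$ with a polynomial $F_p$ and
\[
\gamma_p(M,X)=\frac{1-X}{1-\xi p^{N/2}X}\prod_{i=1}^{N/2}(1-p^{2i}X^2),\qquad \xi=\Bigl(\frac{D_M}p\Bigr).
\]
The function in (\ref{eq:A}) is $\widetilde F_p(M,X)=X^{-\ord_pf_M}F_p(M,p^{-(N+1)/2}X)$. It equals $1$ if $p\nmid f_M$ (cf.~\cite{Ik,Ki}). We put $A(M)=0$ if $M$ is not half-integral. Note that $A(-M)=A(M)$.

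We need the decomposition of densities into primitive densities (cf.~\cite{Bo,Ki}). Let $L$ be an integral $\Z_p$-lattice of rank $n$. The density $b_p^*(L,p^{-s})$ of primitive representations of $L$ by $\Hy^s$ is given by a polynomial $b_p^*(L,X)$ which is a product of factors $1\pm p^iX$ with $i\in\Z$. For $M'$ of size $m$ we have
\begin{equation}\label{eq:prim}
b_p(L\perp M',p^{-s})=\sum_{L'\supset L}[L':L]^{n+m+1-2s}\,b_p^*(L',p^{-s})\,\delta\bigl(L'(-1)\perp\Hy^{s-n},M'\bigr).
\end{equation}
Here $L'$ runs over the integral lattices in $\Q_pL$ which contain $L$, and $\delta(\Lambda,M')$ is the density of representations of $M'$ by $\Lambda$. To obtain (\ref{eq:prim}), sort the representations according to the saturation $L'$ of the image of $L$. By Witt's theorem, a primitive copy of $L'$ in $\Hy^s$ has orthogonal complement $L'(-1)\perp\Hy^{s-n}$. The power of $[L':L]$ is the Jacobian of the change of basis.

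\begin{lemma}\label{lem:stable}
We have $\widetilde F_p(\Hy\perp M,X)=\widetilde F_p(M,X)$ and $A(\Hy\perp M)=A(M)$.
\end{lemma}
\begin{proof}
The numbers $D_M$ and $f_M$ do not change when $\Hy$ is added. By (\ref{eq:prim}),
\[
b_p(\Hy\perp M,X)=(1-X)(1+pX)\,b_p(M,pX).
\]
The function $\gamma_p$ satisfies the same identity. Hence $F_p(\Hy\perp M,X)=F_p(M,pX)$, and the lemma follows.
\end{proof}

\subsection{Theta components}
Let $L$ be a non-degenerate integral lattice of any signature and let $m\ge1$. Let $\rho_L$ be the Weil representation of the metaplectic cover of $\Gamma_m$ on $\C[(L^*/L)^m]$. It is unitary, it depends only on the discriminant form of $L$, and $\rho_{L(-1)}=\overline{\rho_L}$. If $L$ is positive definite, we put
\[
\vartheta_{L,\mu}(W,z)=\sum_{x\in\mu+L^m}e\bigl(Q(x)W\bigr)\,e\bigl((x,z)\bigr),\qquad z\in(L\otimes\C)^m.
\]
The series $\vartheta_{L,\mu}(W)=\vartheta_{L,\mu}(W,0)$ form a modular form of weight $\frac12\rank L$ and type $\rho_L$.

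For $x\in(L^*)^m$ and $S\in\Sym_m^*$, let $L[x,S]$ be the lattice $L\oplus\Z^m$ with the form
\[
Q(v)+(v,xw)+S[w]=Q(v+xw)+S'[w],\qquad S':=S-Q(x).
\]
Its isometry class depends only on $\mu=x\bmod L^m$ and on $S'$. Assume that $\sgn L+m\equiv2\kappa\bmod4$. We define
\[
H_{L,\mu}(W)=\sum_{S\in\Sym_m^*,\ S'>0}A(L[x,S])\,e(S'W).
\]

\begin{prop}\label{prop:H}
The vector $H_L=(H_{L,\mu})_\mu$ is a holomorphic cusp form of degree $m$, weight $\kappa+\frac m2$ and type $\overline{\rho_L}$.
\end{prop}
\begin{proof}
If $L$ is positive definite, then $\sum_\mu H_{L,\mu}(W)\vartheta_{L,\mu}(W,z)$ is the Fourier-Jacobi coefficient of index $L$ of Ikeda's lift to degree $\rank L+m$. The assertion is then the theta decomposition of a Jacobi cusp form (cf.~\cite{Zi}).

In general, choose $j\ge0$ such that the negative index of $L\perp\Hy^j$ is divisible by $4$. Over $\R$ this lattice has the same determinant and Hasse invariant as a positive definite one. Hence there is a positive definite lattice $L^+$ with $L_p^+\cong(L\perp\Hy^j)_p$ for all primes $p$, and $\rank L^+\equiv\sgn L\bmod8$. These isometries identify the discriminant forms of $L$ and $L^+$. The lattice attached to $(L^+,\mu,S')$ is isometric to $L[x,S]\perp\Hy^j$ at all primes. So Lemma~\ref{lem:stable} gives $H_L=H_{L^+}$.
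\end{proof}

\section{The Miyawaki lift of type II}\label{sec:II}

We keep the notation of Theorem~\ref{thm:II} and put $N=n+r$. Since $k$ is even and $k>n+r$, we have
\[
n-r\equiv r-n\equiv2\kappa\bmod4,\qquad l>2r,\qquad \kappa=l+\tfrac{n-r}2>r+\tfrac32.
\]
As in \cite{Ik}, we prove modularity through Fourier-Jacobi coefficients. The new point is that these coefficients are sums of holomorphic projections.

We use the following form of holomorphic projection (Sturm~\cite{St}). Let $\Phi(W)$, $W=X+iY$, be a continuous function of degree $m$ which transforms with weight $w>2m$ and type $\overline{\rho_L}$ or trivial type. Assume that $(\det Y)^{w/2}\Phi$ is bounded. Then the holomorphic cusp form which has the same Petersson products with all cusp forms as $\Phi$ has the $S$-th coefficient
\begin{equation}\label{eq:sturm}
c\,(\det S)^{w-\frac{m+1}2}\int_{Y>0}\int_{X\bmod1}\Phi(W)\,\overline{e(SW)}\,(\det Y)^{w-m-1}dX\,dY,
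\end{equation}
where $c=c(w,m)\neq0$. The formula is applied to each component, and it follows by unfolding Poincar\'e series.

\subsection{Modularity in the variable $W$}

\begin{prop}\label{prop:W}
The sums defining $C(T,S)$ exist. For fixed $T$ the series $\K_T=\sum_SC(T,S)e(SW)$ belongs to $S_l(\Gamma_r)$. With $L=L_T$ and a constant $c\ne0$ independent of $T$ and $g$, we have
\begin{equation}\label{eq:coeff}
\langle\K_T,g\rangle=c\,(\det T)^{-r/2}\,\bigl\langle H_{L(-1)},\,g\,\vartheta_L\bigr\rangle\qquad(g\in S_l(\Gamma_r)).
\end{equation}
\end{prop}
\begin{proof}
By Proposition~\ref{prop:H}, $H=H_{L(-1)}$ is a cusp form of degree $r$, weight $\kappa+\frac r2=l+\frac n2$ and type $\rho_L$. For real $z$ put
\[
\Phi(W,z)=(\det Y)^{n/2}\sum_\mu H_\mu(W)\,\overline{\vartheta_{L,\mu}(W,z)}.
\]
Then $\Phi(W,0)$ transforms with weight $l$.

We claim that $(\det Y)^{l/2}\Phi(W,z)$ is bounded in both variables. For complex $z$, the function
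\[
(\det Y)^{n/4}\,\|\vartheta_L(W,z)\|\,e^{-2\pi\tr(Q(\mathrm{Im}\,z)Y^{-1})}
\]
is invariant under the Jacobi group. It is $O((\det Y)^{n/4})$, uniformly in $z$, for $W$ in the Siegel fundamental domain. The function $(\det Y)^{l/2+n/4}\|H(W)\|$ is invariant and decays exponentially on that domain. The claim follows by taking the product.

Since $l>2r$, the integral
\[
\beta(z)=\int_{Y>0}\int_{X\bmod1}\Phi(W,z)\,\overline{e(SW)}\,(\det Y)^{l-r-1}dX\,dY
\]
converges absolutely and uniformly. It is a continuous periodic function of $z$. For $x=\frac12T^{-1}R\in(L^*)^r$, the lattice $L(-1)[x,S]$ has Gram matrix $-M$. Its matrix $S'$ is $S+Q(x)$, where $Q$ is the form of $L$, and $|\det M|=\det T\det S'$. Hence the coefficient of $e(-(x,z))$ in $\beta$ is
\[
A(M)\int_{Y>0}e^{-4\pi\tr(S'Y)}(\det Y)^{l+\frac n2-r-1}dY=c'\,(\det T)^{\kappa-\frac12}\frac{A(M)}{|\det M|^{\kappa-\frac12}}
\]
with $c'\ne0$. So the sum $\sum^*_R$ exists. By (\ref{eq:sturm}), $\K_T$ is a constant multiple of $(\det T)^{k-\kappa-n/2}$ times the holomorphic projection of $\Phi(W,0)$. Finally $k-\kappa-\frac n2=-\frac r2$.
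\end{proof}

\subsection{Modularity in the variable $Z$}

\begin{prop}\label{prop:Z}
For fixed $S$ the series $\sum_TC(T,S)e(TZ)$ belongs to $S_k(\Gamma_n)$.
\end{prop}
\begin{proof}
We have $C(T[a],S)=C(T,S)$ for $a\in\GL_n(\Z)$. By the theorem of Bruinier and Raum~\cite{BR}, a formal series with this symmetry is a Siegel modular form if its Fourier-Jacobi coefficients with indices of size $n-1$ are Jacobi forms. So fix the upper left block $T_0>0$ of $T$, of size $n-1$.

Let $R_0$ consist of the first $n-1$ rows of $R$, and fix $R_0$ for the moment. Let $L_1$ be the lattice with Gram matrix $\smat{T_0}{R_0/2}{{}^tR_0/2}{-S}$. It has signature $(n-1,r)$ and contains $L_0=L_{T_0}$ as a primitive sublattice. The orthogonal complement $L_2$ of $L_0$ in $L_1$ is negative definite of rank $r$.

The matrices $M$ with these $T_0$, $R_0$ and $S$ correspond to the lattices $L_1[y,t]$ with $y\in L_1^*$ and $t\in\Z$. Write $y=y_0+y_2$ with $y_i\in L_i^*$. Then $T$ corresponds to $L_0[y_0,t]$. With $t'=t-Q(y_0)$, the numbers $\det T$ and $|\det M|$ are fixed multiples of $t'$ and of $t'+|Q(y_2)|$, respectively. Thus the contribution of $R_0$ to $C(T,S)$ is
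\begin{equation}\label{eq:inner}
t'^{\,k-\frac{n+1}2}\sum_{y_2\,:\,y_0+y_2\in L_1^*}\frac{A(L_1[y_0+y_2,t])}{(t'+|Q(y_2)|)^{\kappa-\frac12}},
\end{equation}
up to a factor which depends only on $T_0$, $R_0$ and $S$.

The numerators are coefficients of the cusp form $H_{L_1}$ of degree one and weight $\kappa+\frac12$. By Hecke's bound the sum converges absolutely, because $\kappa>r+\frac32$. For $\mu\in L_0^*/L_0$ and $\nu\in L_2^*/L_2$, put $H_{\mu,\nu}=H_{L_1,\mu+\nu}$ if $\mu+\nu$ lies in $L_1^*$, and $H_{\mu,\nu}=0$ otherwise. This is the usual passage to a sublattice of finite index, and it gives a cusp form of type $\overline{\rho_{L_0}}\otimes\overline{\rho_{L_2}}$. So the functions
\[
\Phi_\mu(\tau)=(\mathrm{Im}\,\tau)^{r/2}\sum_\nu H_{\mu,\nu}(\tau)\,\overline{\vartheta_{L_2(-1),\nu}(\tau)}
\]
transform with type $\overline{\rho_{L_0}}$ and weight $w=\kappa+\frac12-\frac r2=k-\frac{n-1}2>2$, and they decay at the cusp. We have $w-1=k-\frac{n+1}2$ and $w-1+\frac r2=\kappa-\frac12$. By (\ref{eq:sturm}), the expression (\ref{eq:inner}) is a constant multiple of the $t'$-th coefficient of the $y_0$-component of the holomorphic projection of $(\Phi_\mu)$. By the theta decomposition, the contribution of each $R_0$ is therefore a Jacobi cusp form of weight $k$ and index $T_0$.

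It remains to sum over $R_0$. Consider the continuous function which defines $\sum^*_R$, and set the variables dual to the last row of $R$ equal to zero. The result is a continuous function whose Fourier coefficients are the absolutely convergent sums over the last row. By Fej\'er's theorem, $C(T,S)$ is a limit of finite linear combinations of the contributions of the matrices $R_0$, with weights independent of $T$. The space of Jacobi cusp forms of weight $k$ and index $T_0$ has finite dimension, so it is closed under coefficientwise limits. This proves the proposition.
\end{proof}

\subsection{Hecke operators}
Fix a prime $p$. For $\alpha\in\C^\times$ let $\varphi_\alpha:\mathcal H_n\to\mathcal H_r$ be the homomorphism which specializes $n-r$ of the Satake variables to $\alpha p^{\frac{n-r+1}2-i}$, $1\le i\le n-r$.

An element $t\in\mathcal H_n$ is a linear combination $\sum_jc_j\,\bn(b_j)\bm(a_j)K_n$ of cosets with $a_j\in\GL_n(\Z[1/p])$. We let it act on functions of $T$ by
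\[
(tu)(T)=\sum_jc_j\,e_p(Tb_j)\,u(T[a_j]).
\]
By (\ref{eq:translate}) this is the action on the normalized coefficients $a_F(T)(\det T)^{-k/2}$. Through the block diagonal embedding $G_n\times G_r\subset G_N$, the same formula defines operators $(t,1)$ and $(1,t')$, $t'\in\mathcal H_r$, on functions of $M$. We put $\widetilde A(M)=A(M)|\det M|^{-\kappa/2-N/4}$.

\begin{lemma}\label{lem:hecke}
For $t\in\mathcal H_n$ we have $(t,1)\widetilde A=(1,\varphi_{\alpha_p}(t))\widetilde A$.
\end{lemma}
\begin{proof}
We use the open orbit argument of Ikeda~\cite{Ik2}. Let $\phi$ be the right $K_N$-invariant function on $G_N$ with $\phi(\bn(b)\bm(a))=|\det a|_p^s$. Put $\alpha=p^{(N+1)/2-s}$.

The group $G_n\times G_r$ has an open dense orbit on the Lagrangian subspaces of $\Q_p^{2N}$. It is represented by the sum of an isotropic subspace of $\Q_p^{2n}$ of dimension $n-r$ and the graph of an anti-isometry. Choose $\eta\in G_N$ which carries this Lagrangian to the standard one, and put $\phi'(x,y)=\phi(\eta\cdot(x,y))$. Let $P\subset G_n$ be the parabolic subgroup with Levi factor $\GL_{n-r}\times G_r$. Let $\iota$ be conjugation by $\mathrm{diag}(1_r,-1_r)$, which acts trivially on $\mathcal H_r$. If $q\in P$ has Levi component $(a,y_0^\iota)$, then
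\[
\phi'(qx,y_0y)=|\det a|_p^s\,\phi'(x,y).
\]
A right $K_n\times K_r$-invariant function with this property is determined by the $K_r$-biinvariant function $y\mapsto\phi'(y,1)$ on the factor $G_r$ of the Levi subgroup. The square root of the modulus of $P$ is $|\det a|_p^{(N+1)/2}$. Hence $t\in\mathcal H_n$ acts on this biinvariant function by right convolution with $\varphi_\alpha(t)$, while $t'\in\mathcal H_r$ acts by left convolution. Convolution of biinvariant functions is commutative. Thus $(t,1)\phi=(1,\varphi_\alpha(t))\phi$ on the open orbit, and so everywhere.

Let $J=\smat0{-1}10\in G_N$. For large $\mathrm{Re}\,s$ we have
\[
\int\phi\bigl(J\bn(b')\bn(b)\bm(a)\bigr)e_p(-Mb')\,db'=e_p(Mb)\,|\det a|_p^{N+1-s}\,b_p(M[a],p^{-s}).
\]
So $u_s(M)=|\det M|_p^{(N+1-s)/2}b_p(M,p^{-s})$ satisfies $(t,1)u_s=(1,\varphi_\alpha(t))u_s$. Both sides are entire in $s$, and we may take $\alpha=\alpha_p$. By (\ref{eq:A}), $\widetilde A$ is then the product of $u_s$ and a function invariant under $\GL_N(\Z[1/p])$. The lemma follows.
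\end{proof}

\subsection{Proof of Theorem~\ref{thm:II}}
Propositions~\ref{prop:W} and~\ref{prop:Z} give $\K\in S_k(\Gamma_n)\otimes S_l(\Gamma_r)$. Since $k-n=l-r=\kappa-\frac N2$, we have
\[
\frac{C(T,S)}{(\det T)^{k/2}(\det S)^{l/2}}=\sideset{}{^*}\sum_R\widetilde A(M)\,\omega(M),\qquad
\omega(M)=\Bigl(\frac{\det T\det S}{|\det M|}\Bigr)^{\frac{k-n-1}2}.
\]
The function $\omega$ is invariant under $\GL_n(\Q)\times\GL_r(\Q)$. Multiply the identity of Lemma~\ref{lem:hecke} by $\omega(M)$ and apply $\sum^*$ over $R\in p^{-j}M_{n,r}(\Z)$, with $j$ so large that all non-zero terms are included. This is allowed because $\sum^*$ is linear and is unchanged by an invertible rational linear change of the variable $R$. The sign in the block $-S$ has no effect, since $\iota$ acts trivially on $\mathcal H_r$.

We find that $t$ acts on $\K$ in the variable $Z$ as $\varphi_{\alpha_p}(t)$ acts in the variable $W$. So if $\F^{\mathrm{II}}_{f,g}$ is not zero, it is an eigenform. Its Satake parameter consists of that of $g$ and of the numbers $\alpha_pp^{\frac{n-r+1}2-i}$, $1\le i\le n-r$. As $\kappa+\frac{n-r}2=k$, this is (\ref{eq:LII}). \qed

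\section{Lifts of two elliptic modular forms}\label{sec:two}

In this section $r=1$ and $n$ is odd. We put $\epsilon=1$ for type~I and $\epsilon=-1$ for type~II. In both cases $2\kappa$ and $l$ denote the weights of $f$ and $g$.

\subsection{Linear combinations of Siegel series}

\begin{lemma}\label{lem:span}
Let $V_p$ be a quadratic space over $\Q_p$ of odd dimension $n\ge5$, and let $|X|=p^{-(n+2)/2}$. Let $\mathcal S_p$ be the span of the functions
\[
m\longmapsto b_p(L\perp\langle\epsilon m\rangle,X)\qquad(m\in\Z_p,\ m\ne0),
\]
where $L$ runs over the integral lattices in $V_p$. Then $\mathcal S_p$ contains the characteristic function of $\Z_p^\times$. If $p$ is odd and $V_p$ is spanned by a unimodular lattice, then $\mathcal S_p$ also contains the characteristic function of $(\Z_p^\times)^2$.
\end{lemma}
\begin{proof}
Put $\Theta_L(t)=\int_Le_p(tQ(v))\,dv$, where $L$ has volume one. Let $B_0=\Z_p$ and $B_j=p^{-j}\Z_p^\times$ for $j\ge1$. We have $\Theta_{\Hy}=p^{-j}$ on $B_j$. Hence, for $X=p^{-s}$, the density of representations of $\epsilon m$ by $L(-1)\perp\Hy^{s-n}$ is
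\[
\delta_L(m)=\sum_{j\ge0}(p^nX)^j\int_{B_j}\Theta_L(t)\,e_p(\epsilon mt)\,dt.
\]
The sum is finite for each $m\ne0$, so (\ref{eq:prim}) is an identity of polynomials in $X$. Our $X$ has $|X|\notin p^{\Z}$, and therefore $b_p^*(L,X)\ne0$. By induction on $\ord_p\det L$, the identity (\ref{eq:prim}) gives $\delta_L\in\mathcal S_p$ for all $L$.

Since $n\ge5$, we can write $V_p=V'\perp\Q_p\Hy$. Let $L'$ be an integral lattice in $V'$ and take $L=L'\perp\Hy(p^j)$. Then $\Theta_L=\Theta_{L'}\,\theta_j$ with $\theta_j(t)=\min(1,p^j|t|_p^{-1})$. The function $\theta_{j+1}-p\theta_j$ is $1-p$ times the characteristic function of $p^{-j}\Z_p$. So each of the functions $m\mapsto\int_{B_j}\Theta_{L'}(t)e_p(\epsilon mt)\,dt$ lies in $\mathcal S_p$. For $j=0$ this is the constant $1$. The sum for $j=0$ and $j=1$ is
\[
m\longmapsto p\cdot\mathrm{vol}\{v\in L':Q(v)\equiv-\epsilon m\bmod p\}.
\]
If $Q(L')\subset p\Z_p$, this is a multiple of the characteristic function of $p\Z_p$. The first assertion follows.

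Under the second assumption $V'$ is isotropic, so it represents $-\epsilon$. Take $L'=\langle-\epsilon\rangle\perp L''$ with $Q(L'')\subset p\Z_p$. We obtain the number of solutions of $x^2\equiv m\bmod p$, and the second assertion follows.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nonzero}}
We first average the Fourier coefficients over a genus by Siegel's formula, as Kim and Yamauchi~\cite{KY} do for type~I. This leads to a Rankin-Selberg series. We then isolate one term of that series by Lemma~\ref{lem:span}.

Suppose that the lift vanishes. By the definition for type~I, and by (\ref{eq:coeff}) for type~II, we have
\[
\Bigl\langle\sum_\mu H_{L,\mu}\vartheta_{L,\mu},\,g\Bigr\rangle=0\qquad\text{or}\qquad\bigl\langle H_{L(-1)},\,g\,\vartheta_L\bigr\rangle=0,
\]
respectively, for every positive definite integral lattice $L$ of rank $n$. Replace $L$ by $uL$, where $u$ lies in the adelic orthogonal group, and identify the discriminant groups by $u$. The form $H_{L(\epsilon)}$ does not change. By Siegel's formula (cf.~\cite{We}), the average of $\vartheta_{uL}$ is the Eisenstein series of weight $n/2$ and type $\rho_L$ attached to the zero coset. This series converges absolutely because $n\ge5$. Unfolding it, we obtain
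\begin{equation}\label{eq:RS}
\sum_{m\ge1}A(L\perp\langle\epsilon m\rangle)\,a_g(m)\,m^{-w}=0,\qquad w=\frac{\kappa+l}2+\frac{n-3}4.
\end{equation}
Here $w=k-1$ for type~I and $w=\kappa-\frac12$ for type~II. The first two factors are coefficients of cusp forms of weights $\kappa+\frac12$ and $l$. In mean square they have size at most a constant times $m^{\kappa/2-1/4}$ and $m^{(l-1)/2}$. Since $n/4>1$, the series (\ref{eq:RS}) converges absolutely.

Choose a fundamental discriminant $D$ with $(-1)^\kappa D>0$ and $c(|D|)\ne0$. Put $L^0=\langle1,\dots,1,|D|\rangle$, $V=\Q L^0$ and $M_m=L^0\perp\langle\epsilon m\rangle$. Then $D_{M_1}=D$. Put $X_p=p^{-(n+2)/2}\alpha_p$. By Deligne's theorem $|\alpha_p|=1$, so $\gamma_p(M_m,X_p)$ is finite and non-zero.

Let $\Sigma$ be a finite set of primes, and let $L\subset V$ be an integral lattice which agrees with $L^0$ outside $\Sigma$. Passing from $M_m$ to $L\perp\langle\epsilon m\rangle$ does not change $D_M$ or $\gamma_p$, and it multiplies $f_M$ by a number independent of $m$. Hence $A(L\perp\langle\epsilon m\rangle)$ equals
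\[
A^\Sigma(m)\prod_{p\in\Sigma}b_p(L_p\perp\langle\epsilon m\rangle,X_p)
\]
up to a non-zero factor independent of $m$, where
\[
A^\Sigma(m)=c(|D_{M_m}|)\,f_{M_m}^{\kappa-\frac12}\prod_{p\notin\Sigma}\widetilde F_p(M_m,\alpha_p)\prod_{p\in\Sigma}\frac{\alpha_p^{-\ord_pf_{M_m}}}{\gamma_p(M_m,X_p)}.
\]
The lattices $L_p$, $p\in\Sigma$, can be chosen independently. So (\ref{eq:RS}) gives, for all $\xi_p\in\mathcal S_p$, an absolutely convergent relation
\begin{equation}\label{eq:twist}
\sum_{m\ge1}A^\Sigma(m)\,a_g(m)\,m^{-w}\prod_{p\in\Sigma}\xi_p(m)=0.
\end{equation}

Let $\Sigma_0$ be the set of primes dividing $2D$. For $p\in\Sigma_0$ let $\xi_p$ be the characteristic function of $\Z_p^\times$. Denote by $u(m)$ the $m$-th term of (\ref{eq:twist}) for $\Sigma=\Sigma_0$. Then $\sum|u(m)|<\infty$ and $u(1)\ne0$.

For $p\notin\Sigma_0$ let $\xi_p$ be the characteristic function of $(\Z_p^\times)^2$. On its support we have $p\nmid f_{M_m}$ and $\widetilde F_p(M_m,\alpha_p)=1$, and $\gamma_p(M_m,X_p)$ is constant. So, for every finite $\Sigma\supset\Sigma_0$, the relation (\ref{eq:twist}) becomes
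\[
\sum_{m\ge1}u(m)\prod_{p\in\Sigma\setminus\Sigma_0}\xi_p(m)=0.
\]
Let $\Sigma$ increase to the set of all primes. Every term with $m>1$ is eventually zero. Dominated convergence gives $u(1)=0$, which is a contradiction. \qed

\subsection{Proof of Corollary~\ref{cor:basis}}
An eigenform with one of the two given $L$-functions lies in $\M_k^{n,1}$ by Proposition~\ref{prop:yes} and Lemma~\ref{lem:local}.

Conversely, let $F\in\M_k^{n,1}$ be an eigenform. By Theorem~\ref{thm:maass} its parameter contains $\pi_f[d]$ with $d$ even and $n-1\le d\le n$. So $d=n-1$, and the rest of the parameter has dimension three. By Section~\ref{ss:arthur} the remaining summands have $d_i=1$ and odd $m_i$. By (A2) there is only one such summand. It is a self-dual cuspidal representation of $\mathrm{PGL}_3$ of level one, with infinitesimal character $\{0,\pm w\}$ for an integer $w\ge2$. Such a representation is the adjoint lift of a unique normalized eigenform $g\in S_{w+1}(\Gamma_1)$ (cf.~\cite[Chapter~4]{CR}).

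The positive numbers in (A2) which come from $\pi_f[n-1]$ are $n-1$ consecutive integers with mean $\kappa-\frac12$. Hence either $w=k-1$ and $2\kappa=2k-n-1$, or $w=k-n$ and $2\kappa=2k-n+1$. These are the cases (\ref{eq:LI}) and (\ref{eq:LII}).

Let $n\ge5$. By Theorem~\ref{thm:nonzero} the corresponding lift is not zero, and by (A3) it is a multiple of $F$. Different lifts have different parameters, so they are linearly independent. \qed

\end{document}
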